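\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\title{On the size of the Green function of the discrete Schr\"odinger equation with a Bernoulli potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We consider $\Delta+V$ on $\Z^d$, $d\geq3$, with any bounded, nonconstant i.i.d.\ potential, for example a Bernoulli potential. We prove that for large $T$ its Green function satisfies
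$$\PP\big(|G(0,0;z)|\geq T\big)\leq\exp\big(-(\log T)^c\big),$$
uniformly over all $z\in\CC\setminus\R$. There is no restriction on the energy or on the strength of the disorder.

It follows that the integrated density of states has modulus of continuity $\exp(-|\log\eps|^c)$ at every energy. The bound of Craig and Simon is $C/|\log\eps|$.

The proof rests on unique continuation: solutions with few sources have no holes in their supports, and they do not satisfy quadratic relations from a prescribed algebraic family at many sites.
\end{abstract}

\section{Introduction}

Bourgain and Kenig \cite{BK} proved localisation near the bottom of the spectrum for the continuous Anderson--Bernoulli model. A Bernoulli potential cannot be averaged like a potential with a density, and they used unique continuation to show that resonances are unlikely nevertheless. On $\Z^d$ this tool is much weaker. Krymskii \cite{Kr} showed that the support of a solution has dimension at least $\log_2d-7$, and the true exponent is only $\lceil d/2\rceil$ \cite{Li,LSZ}. Localisation near the edge on the lattice was proved by Ding and Smart \cite{DS} for $d=2$, by Li and Zhang \cite{LZ} for $d=3$, and by Li, Liu and Zhang \cite{LLZ} for all $d$. Ganguly and Nachmias \cite{GN} then showed that, with high probability, all eigenfunctions in a box have almost full support.

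In these proofs of localisation, resonances are estimated inside a multiscale induction, using decay which is already known at smaller scales. We are interested in resonances at an arbitrary energy, where for $d\geq3$ no such decay is expected.

Throughout, the $V_x$, $x\in\Z^d$, are independent real random variables such that, for some $K\geq1$ and $0<\delta<1$,
\begin{equation}\label{V}
|V_x|\leq K,\qquad \PP(|V_x-v|\geq\delta)\geq\delta\quad\text{for all }v\in\R .
\end{equation}
Every bounded, nonconstant i.i.d.\ potential satisfies \eqref{V}. Let $G(x,y;z)$ be the kernel of $(\Delta+V-z)^{-1}$. If $V_0$ has a bounded density, averaging over $V_0$ gives $\PP(|G(0,0;z)|\geq T)\leq C/T$. This a priori bound is the starting point of the method of Aizenman and Molchanov \cite{AM}. For a fair Bernoulli potential the same averaging gives only $1/2$.

\textbf{Question.} For a Bernoulli potential, does $\PP(|G(0,0;z)|\geq T)$ tend to zero as $T\to\infty$, uniformly in $z$? If so, how fast?

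The question is tied to the regularity of the integrated density of states $\mathcal N$. This function is Lipschitz if the potential has a bounded density \cite{We}, and it is H\"older if $d=1$ \cite{CKM}. For Bernoulli potentials in higher dimensions and general energies, the best published bound that we know is that of Craig and Simon \cite{CS},
$$\mathcal N(E+\eps)-\mathcal N(E-\eps)\leq C/|\log\eps|,$$
which makes no use of independence; see also \cite{BKl}.

Our results are as follows. In Section \ref{s2} we prove that a solution which has few sources and obeys a fixed symmetric boundary condition is not too small on any small cube. In Section \ref{s3} we use this to bound the probability of a resonance in a finite cube, uniformly over such boundary conditions. In Section \ref{s4} we answer the question for $d\geq3$:
$$\sup_{z\notin\R}\PP\big(|G(0,0;z)|\geq T\big)\leq e^{-(\log T)^c},\qquad
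\sup_{E\in\R}\big(\mathcal N(E+\eps)-\mathcal N(E-\eps)\big)\leq e^{-|\log\eps|^c}.$$
We do not reach a power of $T$, which would give H\"older continuity. We also do not treat $d=2$, since we use binomial coefficients which appear in the solution of the Cauchy problem only for $d\geq3$.

Here is the idea. Suppose that resonances are not very rare. An entropy argument then gives a few sites $y_1,\dots,y_j$ such that, for many $y$, two different choices of the potential at $y_1,\dots,y_j$ produce almost the same value of $G(y,y)$. Each such coincidence is a quadratic relation between the values at $y$ of $j$ solutions. In a cube of side $n$ these solutions have about $jn^{d-1}$ degrees of freedom, which is too few to satisfy all the relations.

Several ingredients are borrowed. Lemma \ref{linear} is a version of the propagation lemma of \cite{LLZ}, and the choice of a sparse shell in Lemma \ref{steep} also follows \cite{LLZ}. Theorem \ref{holes} is a quantitative relative, at fixed energy, of the absence of islands of zeros in \cite{GN}. The Littlewood--Offord inequality is applied along diagonals in \cite{GN}, as it is in our Lemma \ref{pascal}. The decoupling of quadratic forms is that of Costello, Tao and Vu \cite{CTV}. Lemma \ref{cuts} is modelled on the proof of B\'ezout's theorem by Hilbert functions.

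We write $Q_r(p)=\{x\in\Z^d:|x-p|_\infty\leq r\}$ and $Q_r=Q_r(0)$. The constants $C,c>0$ and the meaning of ``large'' depend only on $d,K,\delta$. We fix a large integer $A=A(d)$.

\begin{defn}
Let $\Lambda\supset Q_{h+1}$ be a finite subset of $\Z^d$. A matrix $M$ on $\Lambda$ is \textit{admissible on $Q_h$} if $M-V1_{Q_h}$ is deterministic, $M^{\top}=M$, and
$$(Mf)(x)=\sum_{|y-x|=1}f(y)+(V_x+W_x)f(x),\qquad x\in Q_h,$$
with $W_x\in\CC$ and $|W_x|\leq K$. We write $G=M^{-1}$.
\end{defn}

The entries of $M$ outside $Q_h$ play the role of a boundary condition. If $\im M\leq-\eps<0$ as a quadratic form, then $\|G\|\leq1/\eps$ and
\begin{equation}\label{ward}
\im G(y,y)=\langle G\delta_y,(-\im M)G\delta_y\rangle .
\end{equation}
We often solve the equation in the direction $e_1$:
\begin{equation}\label{step}
f(x+e_1)=(Mf)(x)-(V_x+W_x)f(x)-f(x-e_1)-\sum_{i\geq2}\big(f(x+e_i)+f(x-e_i)\big).
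\end{equation}
In $m$ steps the data are amplified by at most $C^m$. The numbers $V_x$ and $(Mf)(x)$ influence $f(y)$ only if
\begin{equation}\label{cone}
y_1-x_1-1-\sum_{i\geq2}|y_i-x_i|\geq0 .
\end{equation}

\section{Absence of holes}\label{s2}

\begin{thm}\label{holes}
Let $d\geq2$ and $k\geq1$, and let $s\geq k^A$ be a large integer. Put $r=s^3$, take an integer $n\geq s^8$ and put $R=n^2$. Let $M$ be admissible on $Q_{2R}$, with $\im M\leq-\eps$ and $\log(1/\eps)+R^3\leq e^s$. Let $Z\subset Q_{R/2}$ consist of at most $k$ points at mutual $\ell^\infty$ distances at least $10n$. The values of $V$ on $Z$ may be fixed arbitrarily in $[-K,K]$. Put
$$U=\{p\in Q_R:\operatorname{dist}_\infty(p,Z)\geq n\},\qquad \psi_f(p)=\log\max_{Q_r(p)}|f|.$$
Then, with probability at least $1-R^{2d}e^{-\sqrt s}$, every $f\neq0$ with $\supp Mf\subset Z$ satisfies
\begin{align}
|\psi_f(p)-\psi_f(p')|&\leq3s^7 &&\text{for }p,p'\in U,\ |p-p'|_\infty\leq1,\label{lip}\\
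\psi_f(p)&\geq\log\max_Z(|f|+|Mf|)-R^2&&\text{for }p\in U.\label{low}
\end{align}
\end{thm}

\begin{rem}
The boundary condition is essential. For any potential, solving \eqref{step} from a point source outside the cube gives a solution which vanishes outside a cone.
\end{rem}

We first prove two lemmas.

\begin{lemma}\label{linear}
Let $\xi_1,\dots,\xi_N$ be independent and satisfy \eqref{V}. Let $\alpha_i,\alpha_i'$ be linear functionals on $\CC^D$ determined by $\xi_1,\dots,\xi_{i-1}$, and suppose that $\beta_i=\xi_i\alpha_i+\alpha_i'$ has norm at most $T$. Let $L>2/\delta$, put $J=D\log(1+NT^4)/\log L$, and assume $L\geq1+J$. Then for every $\lambda>0$, with probability at least $1-e^{-\lambda}$, all $w$ with $|w|\leq T$ satisfy
$$\#\{i:|\alpha_i(w)|\geq L^3\}\leq C\big(\#\{i:|\beta_i(w)|>1\}+J\log(N+1)+\lambda\big).$$
\end{lemma}

\begin{proof}
For a set $F$ of at most $J$ indices put
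$$q_i(w)=T^{-2}|w|^2+\sum_{l\in F,\ l<i}|\beta_l(w)|^2,$$
and let $\|\cdot\|_i$ be the norm dual to $\sqrt{q_i}$. Call $i$ \textit{large} if $\|\alpha_i\|_i\geq L^2$, and \textit{quiet} if $\|\beta_i\|_i\leq L$.

A large index cannot be quiet for two values of $\xi_i$ at distance $\delta$ or more. So, given the past, it is quiet with probability at most $1-\delta$. Hence $\exp(\frac\delta2\#\text{large}-\#\text{not quiet})$ has expectation at most $1$. By a union bound, with probability at least $1-e^{-\lambda}$ we have, for all $F$,
$$\tfrac\delta2\,\#\text{large}\leq\#\text{not quiet}+J\log(N+1)+\lambda.$$

Given $w$, construct $F$ in increasing order, including $i$ whenever $|\beta_i(w)|\leq1$ and $i$ is not quiet. Each inclusion multiplies $\det q_i$ by more than $L^2$, and the total growth is at most $(1+NT^4)^D$. Thus $|F|\leq J$ and $q_i(w)\leq1+J$. Every $i$ with $|\alpha_i(w)|\geq L^3$ is therefore large. Every $i\notin F$ which is not quiet has $|\beta_i(w)|>1$.
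\end{proof}

\begin{lemma}\label{steep}
Let $s\geq k^A$ be large, let $\kappa\geq s^2$, and let $\nu\in\R^d$ have $|\nu|_\infty=1$. Let $M$ be admissible on $Q_{5ds}$, and let $Z\subset\Lambda\setminus Q_{5ds}$ have at most $k$ points. The probability that some $u$ satisfies
$$\supp Mu\subset Z,\qquad u(0)=1,\qquad |u(x)|\leq e^{\kappa(\nu\cdot x+1)}\ \text{ on }Q_{5ds}$$
is at most $e^{-\sqrt s}$.
\end{lemma}

\begin{proof}
By symmetry assume $\nu_1=1$.

\textbf{Step 1: a sparse shell and a rich slab.} Put $B=100(k+1)$, $\tau_j=\exp(-B^j\kappa)$ and
$$\mathcal A_j=\{x\in Q_{js}:\nu\cdot x\leq j,\ |u(x)|\geq\tau_j\},\qquad1\leq j\leq4d+1.$$
By \eqref{step}, at one of the points $x-e_1$, $x-2e_1$, $x-e_1\pm e_i$ $(i\geq2)$ we have $|u|\geq|u(x)|/C$. None of these moves increases $\nu\cdot x$. Starting at $0$ we get $|\mathcal A_1|\geq s/2$. Since $|\mathcal A_{4d+1}|\leq Cs^d$, there is $j\leq4d$ with $|\mathcal A_{j+1}|\leq s^{1/4}v$, where $v=|\mathcal A_j|$.

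Choose an integer $\rho\in[js+2,(j+1)s-1]$ such that the shell
$$\partial=\{x\in Q_{\rho+1}\setminus Q_{\rho-1}:\nu\cdot x\leq j+1\}$$
meets $\mathcal A_{j+1}$ in a set $I$ of at most $3vs^{-3/4}$ points. On $\mathcal A_j$ we have $-B^j-1\leq\nu\cdot x\leq j$. So for some integer $b\leq j$ the slab $X=\{x\in Q_{js}:b-1<\nu\cdot x\leq b\}$ contains at least $vs^{-1/4}$ points of $\mathcal A_j$.

For given $v\geq s/2$ there are at most $\exp(Cvs^{-3/4}\log s)$ choices of $(j,\rho,b,I)$. It is enough to fix one choice and bound its probability by $2\exp(-cvs^{-1/4})$.

\textbf{Step 2: propagation.} Put $\tau=\tau_j$, $X'=X+e_1$ and $S=X\cup X'$. Condition on $V$ outside $S$, and let $M^0=M-V1_S$. Write $g_y(f)=-(M^0f)(y)$ for $y\in S$, and $w(f)=f|_I$. Let $\mathcal K$ be the convex balanced set of all $f$ such that
$$\supp M^0f\subset S\cup Z,\qquad|f|\leq\tau^{B}\text{ on }\partial\setminus I,\qquad|f|\leq\tau^{-1}\text{ on }I\cup S,\qquad|g_y(f)|\leq\tau^{-1}.$$
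This set is deterministic. It contains $u$, and $g_y(u)=V_yu(y)$.

Order $X$ by nondecreasing first coordinate. Place $X'$ after $X$, in the reverse order. Solving \eqref{step} from the shell gives, for $f\in\mathcal K$ and $y\in S$,
\begin{equation}\label{psi}
|f(y)-\Psi_y(w(f),g(f))|\leq\tau^{B-1}.
\end{equation}
Here $\Psi_y$ is linear, and its coefficients have total modulus at most $\tau^{-1}$. Condition \eqref{cone} implies $\nu\cdot(y-x)\geq1$. Hence for $x\in X$ the form $\Psi_x$ involves only $w$. Also $\Psi_{x+e_1}$ equals $-g_x$ plus terms involving only $w$ and those $g_{x'}$ with $x'\in X$, $x'<x$.

\textbf{Step 3: the boundary condition.} Call $y\in S$ \textit{tied} if $|g_y(f)|\leq\tau^5$ for every $f\in\mathcal K$ such that all entries of $w(f)$, and all $g_{y'}(f)$ with $y'<y$, have modulus at most $\tau^{B/2}$. We claim that for all but $2k$ points $x\in X$, either $x$ or $x+e_1$ is tied.

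Suppose that $x^1<\dots<x^{2k+1}$ are exceptions. Let $f_i$ show that $x^i$ is not tied, and let $f_i'$ show this for $x^i+e_1$. Put
$$\Omega_{il}=\sum_{y\in S}\big(g_y(f_i)f_l'(y)-g_y(f_l')f_i(y)\big).$$
Since $M^0$ is symmetric, $\Omega_{il}=\sum_Z(f'_l\,M^0f_i-f_i\,M^0f_l')$. So $\Omega$ has rank at most $2k$.

By \eqref{psi}, $f_l'=O(\tau^{B/2-1})$ on $S$. Next, $|g_y(f_l')|\leq\tau^{B/2}$ unless $y=x+e_1$ with $x\leq x^l$. Finally, $f_i(x+e_1)=O(\tau^{B/2-1})$ for $x<x^i$, and $f_i(x^i+e_1)=-g_{x^i}(f_i)+O(\tau^{B/2-1})$. Therefore
$$|\Omega_{il}|\leq\tau^{B/2-3}\ \ (l<i),\qquad|\Omega_{ii}|\geq\tau^{10}/2,\qquad|\Omega_{il}|\leq\tau^{-3}\ \ (\text{all }i,l).$$
By the choice of $B$, the diagonal term dominates the expansion of $\det\Omega$. This contradiction proves the claim.

For a tied $y$, the Hahn--Banach theorem gives a linear form $L_y$, with coefficients of total modulus at most $\tau^{-B/2}$, such that
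\begin{equation}\label{tied}
|g_y(f)-L_y(w(f),(g_{y'}(f))_{y'<y})|\leq\tau^5,\qquad f\in\mathcal K .
\end{equation}
Indeed, regard $g_y$ as a functional on the graph of $f\mapsto(w(f),(g_{y'}(f))_{y'<y})$. It has norm at most $\tau^5$ for the seminorm $\max(\|\cdot\|_{\mathcal K},\tau^{-B/2}|\cdot|_\infty)$, and we extend it to the product space.

\textbf{Step 4: revealing the potential.} Reveal $V$ on $S$ in our order. Define functionals on $\CC^I$ recursively by $\alpha_y(w)=\Psi_y(w,(V_x\alpha_x(w))_{x\in X})$. Put
$$\beta_y=V_y\alpha_y-L_y(w,(V_{y'}\alpha_{y'})_{y'<y})\ \text{ for tied }y,\qquad\beta_x=-\alpha_{x+e_1}\ \text{ for untied }x\in X.$$
In both cases $\alpha_y$ and $\beta_y-V_y\alpha_y$ are known before $V_y$ is revealed. At $w=w(u)$, formulas \eqref{psi} and \eqref{tied} give $|\alpha_y(w)-u(y)|\leq\tau^{B-3}$, and $|\beta_y(w)|\leq2\tau^5$ for tied $y$.

We apply Lemma \ref{linear} twice, with $L=\tau^{-1/2}$ and $T=\tau^{-B}$, so that $J\leq CB|I|$. First take the tied points of $X'$, and divide the functionals by $2\tau^5$. We find that at most $C(J\log s+\lambda)$ of these points have $|\alpha_y(w)|>\tau^3$. By the claim, at most $2k+C(J\log s+\lambda)$ points $x\in X$ have $|\beta_x(w)|>\tau^3$.

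Now take the points of $X$, and divide the functionals by $\tau^3$. Since $|\alpha_x(w)|\geq\tau/2$ on $X\cap\mathcal A_j$, we obtain
$$vs^{-1/4}\leq C(k+Bvs^{-3/4}\log s+\lambda),$$
outside an event of probability at most $2e^{-\lambda}$. This inequality is false for $\lambda=cvs^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holes}]
For $p\in U$ put $\Phi(x)=s^6e^{|x-p|/r}$, with the Euclidean norm. Let $r<|y-p|\leq s^4$, and write $\nabla\Phi(y)=\kappa\nu$ with $|\nu|_\infty=1$. Then $\kappa\geq s^2$, and the Hessian of $\Phi$ on $Q_{5ds}(y)$ is $O(\kappa/r)$. Hence
$$\Phi(y+x)-\Phi(y)\leq\kappa(\nu\cdot x+1),\qquad x\in Q_{5ds}.$$
We discard the events of Lemma \ref{steep}, translated to $y$, for all such pairs $(p,y)$. There are fewer than $R^{2d}$ pairs. On the remaining event, $|f|e^{-\Phi}$ cannot attain its maximum at such a point $y$.

Put $m(p)=\max_{Q_r(p)}|f|+\exp(-e^s)\|f\|$. At all the other points $|f|e^{-\Phi}\leq m(p)$, so this inequality holds everywhere. Thus $|f|\leq e^{s^7}m(p)$ on $Q_{3r}(p)$, and $\log m$ changes by at most $2s^7$ between adjacent points of $U$.

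Let $a=\max_Z(|f|+|Mf|)$, attained at $x$. Solve the equation towards $x$ in the directions $\pm e_1$, starting from the layers at distances $n$ and $n+1$. This shows that $|f|\geq C^{-n}a$ somewhere in $U$. Any two points of $U$ are joined in $U$ by a path of length at most $CR$. Hence $m\geq e^{-R^2/2}a$ on $U$. Since $\|f\|\leq ka/\eps$, the second term in $m$ is less than $m/2$. Both \eqref{lip} and \eqref{low} follow.
\end{proof}

\section{Resonances in a finite cube}\label{s3}

\begin{thm}\label{local}
Let $d\geq3$ and let $h$ be large. If $M$ is admissible on $Q_h$ and $\im M\leq-\exp(-h^4)$, then
$$\PP\big(|G(0,0)|\geq e^h\big)\leq\exp(-h^c).$$
\end{thm}

\subsection{Start of proof}

Choose an integer $k$ such that the scales
$$s=k^A,\qquad r=s^3,\qquad t=s^A,\qquad n=t^A,\qquad R=n^2$$
satisfy $n^A\leq h\leq n^{A+1}$. Put $Y_j=Q_n(100nje_1)$ for $1\leq j\leq k$.

Lemma \ref{linear} deals with linear equations. The next lemma will play the same role for algebraic ones.

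\begin{lemma}\label{cuts}
Let $X$ be a finite set and let $\phi$ map $X$ to the unit sphere of a complex Hilbert space. Suppose that $H\geq2$ and
$$\dim\operatorname{span}\{\phi(\xi)^{\otimes m}:\xi\in X\}\leq H(5/4)^m\qquad\text{for all }m\geq1.$$
Let $0<\eta<1/4$. There are an integer $J\leq C\log H$, and a probability measure $\pi_{X'}$ on every nonempty $X'\subset X$, with the following property. Call $X''\subset X'$ a \emph{cut} of $X'$ if some linear functional $\ell$ of norm at most $1$ satisfies
$$|\ell\circ\phi|\leq\eta^J\text{ on }X'',\qquad\pi_{X'}\{|\ell\circ\phi|\geq\eta\}\geq1/2 .$$
Then at most $J$ steps of any decreasing sequence of nonempty subsets of $X$ are cuts.
\end{lemma}

\begin{proof}
Put $a=2/\eta$ and $b_m(\xi)=(a\phi(\xi))^{\otimes m}$. Let $v_m(X')$ be the maximum, over $F\subset X'$, of the logarithm of the volume of $(b_m(\xi))_{\xi\in F}$. By volume we mean the square root of the Gram determinant. Then
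$$m\log a\leq v_m(X')\leq H(5/4)^mm\log a.$$
In a maximising family, each vector is at distance at least $1$ from the span of the others. Fix and order a maximiser $F_m$. For $\xi\in F_m$ let $\mu_m(\xi)\geq0$ be the logarithm of the distance from $b_m(\xi)$ to the span of its predecessors. So $\mu_m$ is a measure of total mass $v_m(X')$.

Choose $2\leq S\leq C\log H$ with $HS(5/8)^S\leq1/2$. Let $\pi_{X'}$ be proportional to $\sum_{m<S}2^{-m}\mu_m$, and put
$$\mathcal Z(X')=\sum_{m=1}^S2^{-m}v_m(X').$$
This quantity is monotone in $X'$ and lies between $\frac12\log a$ and $CH\log a$. Its last term does not exceed its first. It is enough to prove that a cut multiplies it by at most $7/8$, when $J$ is a large constant multiple of $S+\lceil\log H\rceil$.

Let $m<S$. Let $F''$ be a maximiser for $v_{m+1}(X'')$, and put $F^+=F_m\cap\{|\ell\circ\phi|\geq\eta\}$. The contraction $L=\ell\otimes\mathrm{id}$ sends $b_{m+1}(\xi)$ to $a\ell(\phi(\xi))b_m(\xi)$. A unit vector in $E=\operatorname{span}b_{m+1}(F'')$ has coefficients of modulus at most $1$, so $\|L|_E\|\leq|F''|\eta^Ja^{m+1}$. Let $\Pi$ be the projection onto $E^\perp$. For $\xi\in F^+$,
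$$\|L\Pi b_{m+1}(\xi)-a\ell(\phi(\xi))b_m(\xi)\|\leq|F''|\eta^Ja^{2m+2}\leq1/|F^+|.$$
Here $|a\ell(\phi(\xi))|\geq2$. So the linear map taking the vectors $a\ell(\phi(\xi))b_m(\xi)$ to the vectors $L\Pi b_{m+1}(\xi)$ differs from the identity by at most $1/2$ in norm. It follows that the volume of $\Pi b_{m+1}(F^+)$ is at least the volume of $b_m(F^+)$, which is at least $\exp\mu_m(F^+)$. Using the family $F''\cup F^+$ we get
$$v_{m+1}(X')\geq v_{m+1}(X'')+\mu_m(F^+).$$
Multiply by $2^{-m-1}$ and sum over $m<S$. The result is $\mathcal Z(X')-\mathcal Z(X'')\geq\frac14\sum_{m<S}2^{-m}v_m(X')\geq\frac18\mathcal Z(X')$.
\end{proof}

Let $\Gamma(x,\cdot)$ be obtained from \eqref{step} with source $\delta_x$ and with zero values on the layers up to $x_1$. For a site $y$ and an integer $t/5\leq i\leq4t/5$ put
$$p_i(y)=y-(t+1)e_1-ie_2-(t-i)e_3,\qquad\Pi_i=\{x\in Q_{3r}(p_i(y)+4dre_2):x_1=y_1-t-1\}.$$
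Then $|\Gamma(p_i(y),y)|=\binom ti$ for every potential. This is where we use $d\geq3$. Call $i$ \textit{good} if $|\Gamma(x,y)|\geq\binom tie^{-t^{1/4}}$ for all $x\in\Pi_i$. Call $y$ \textit{regular} if all but $t^{0.96}$ of the indices $i$ are good.

\begin{lemma}\label{pascal}
For every potential bounded by $K$ and every $x\in\Pi_i$ we have $|\Gamma(x,y)|+|\Gamma(x-e_1,y)|\leq\binom tie^{t^{1/4}}$. A site $y$ is regular with probability at least $1-t^{-1/200}$.
\end{lemma}

\begin{proof}
Fix $x\in\Pi_i$. Define the \textit{depth} of $z$ as $z_1-x_1-1-\sum_{l\geq2}|z_l-x_l|$. The depth of $y$ lies in $[0,7dr]$. Expand $\Gamma$ as a sum over paths, using \eqref{step}. All but $O(r)$ steps of a path are $e_1+e_2$ or $e_1+e_3$ and have weight $-1$, and $i+O(r)$ of the steps are $e_1+e_2$. This gives the upper bound $\binom tit^{Cr}$.

Put $f=\Gamma(x,\cdot)$ and $f_0=\binom tie^{-t^{1/4}}$. At depth $0$ the values of $|f|$ are multinomial coefficients, and they exceed $f_0$ within distance $t^{0.22}$ of $y$. Let $L=\lceil t^{1/5}\rceil$. Let $\eps_j$ be the maximum of $\PP(|f(z)|<f_0)$ over all $z$ of depth $j$ with $|z-y|_\infty\leq t^{0.22}-jL$. Thus $\eps_0=0$.

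If $z$ has depth $j+1$, the points $z^l=z-e_1-l(e_1+e_2)$, $0\leq l<L$, have depth $j$. By \eqref{cone} they do not influence each other. After conditioning on the potential at all other sites,
$$f(z)=\text{const}+\sum_l\pm f(z^l)V_{z^l}.$$
We use the Littlewood--Offord inequality in the form due to Kolmogorov and Rogozin \cite{Ro}. Applied to the real or imaginary part, it says that if $m$ of the coefficients have modulus at least $f_0$, then the sum lies in a given disc of radius $f_0$ with probability at most $Cm^{-1/2}$. Taking $m=\sqrt L$ and using Markov's inequality, we get
$$\eps_{j+1}\leq\eps_j/(1-L^{-1/2})+CL^{-1/4}.$$
So $\eps_j\leq Crt^{-1/20}$ for $j\leq7dr$. An index fails to be good with probability at most $Cr^dt^{-1/20}\leq t^{-0.045}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{The main lemma in the proof of Theorem \ref{local}}

Let $2\leq j\leq k$, and let $Z$ contain one site from each of $Y_1,\dots,Y_{j-1}$. At each site of $Z$ fix two numbers in $[-K,K]$ at distance at least $\delta$. A \textit{pattern} $\omega$ is a choice of one of these two numbers at each site. Let $M^\omega$ and $G^\omega$ be the matrices with $V=\omega$ on $Z$. Call $y\in Y_j$ a \textit{collision} if
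$$|G^\omega(y,y)-G^{\omega'}(y,y)|\leq e^{-h/3}\qquad\text{for some }\omega\neq\omega'.$$

\begin{lemma}\label{main}
With probability at least $1-e^{-k^2}$ over the potential outside $Z$, there are at most $|Y_j|/k$ collisions.
\end{lemma}

\begin{proof}
Write $Y=Y_j=Q_n(p)$. Let $M^0$ and $G^0$ correspond to $V=0$ on $Z$. The space $\mathcal W=\{f:\supp M^0f\subset Z\}$ has dimension $|Z|<k$. Statements about its elements are made on the event of Theorem \ref{holes}.

\textbf{Step 1: collisions are quadratic relations.} Let $\Sigma$ consist of the two layers $x_1-p_1\in\{-3n-1,-3n\}$ of $Q_{10n}(p)\subset U$. For data $w:\Sigma\to\CC^{|Z|}$, let $g_w:Q_{2n}(p)\to\CC^{|Z|}$ be the solution of \eqref{step} without sources. By \eqref{low}, restriction to $\Sigma$ is injective on $\mathcal W$. Choose a basis of $\mathcal W$ which is orthonormal on $\Sigma$. Regard it as a vector function $g$, with data $w^*$.

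Let $\Theta=G^0|_{Z\times Z}$, so that $\im\Theta>0$. Define an invertible matrix $B$ by $(G^0(z,x))_{z\in Z}=Bg(x)$. Viewing patterns as diagonal matrices, the resolvent identity gives
\begin{equation}\label{quad}
G^\omega(x,x')-G^{\omega'}(x,x')=g(x)^\top P_{\omega\omega'}\,g(x'),
\end{equation}
$$P_{\omega\omega'}=B^\top(1+\omega'\Theta)^{-1}(\omega'-\omega)(1+\Theta\omega)^{-1}B .$$
The matrix $P_{\omega\omega'}$ is symmetric and nonzero. Let $\widehat P_{\omega\omega'}$ be this matrix divided by its Hilbert--Schmidt norm.

We have $M^\omega(G^\omega-G^{\omega'})M^{\omega'}=\omega'-\omega$, which has an entry of modulus at least $\delta$. Since $|g|\leq e^{Cn}$ on $Y$, formula \eqref{low} gives $|M^\omega g|\leq e^{2R^2}$ on $Z$ for every pattern. Therefore $\|P_{\omega\omega'}\|\geq e^{-5R^2}$. At a collision $y$ we thus have, for some $\omega\neq\omega'$,
\begin{equation}\label{rel}
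|g(y)^\top\widehat P_{\omega\omega'}\,g(y)|\leq e^{-h/4}.
\end{equation}

\textbf{Step 2: most sites are sensitive to the potential.} The \textit{block} of $y$ is the part of $Q_{2t}(y)$ in the layers $y_1-t-2$ and $y_1-t-1$. It is a union of \textit{columns} $\{x,x+e_1\}$. For any data $w$, let $g^0_w$ and $\Gamma$ be computed with $V=0$ on the block. Then $g_w(y)=g_w^0(y)+\sum_x\gamma_x$, where the sum is over columns and
$$\gamma_x=-\Gamma(x,y)V_xg^0_w(x)-\Gamma(x+e_1,y)V_{x+e_1}\big(g_w^0(x+e_1)-V_xg_w^0(x)\big).$$
Given $w$ and the potential outside the block, the $\gamma_x$ are independent. Let $X_1$ be the sum over columns with $(y-x)_2<(y-x)_3$, and let $X_2$ be the sum over the others. Say that $w$ is \textit{$\rho$-sensitive} at $y$ if
$$\PP(|\alpha\cdot X_l-\zeta|\leq\rho)\leq e^{-k^2}\qquad\text{for }l=1,2,\text{ all }|\alpha|=1\text{ and all }\zeta\in\CC .$$
Here $w$ is held fixed and only the block is resampled. Put $\rho=e^{-2R^2}$. We claim that, outside an event of probability $e^{-n}$, the data $w^*$ are $2\rho$-sensitive at all but $|Y|/(2k)$ sites of $Y$.

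For a nonzero $f\in\mathcal W$ put $F(i)=\psi_f(p_i(y))+\log\binom ti$. Call $y$ \textit{flat} if, for some such $f$, the oscillation of $F$ is at most $t^{0.97}$ on $[t/5,2t/5]$ or on $[3t/5,4t/5]$.

Suppose that $y$ is regular and not flat. Take $f=\alpha\cdot g$ with $|\alpha|=1$, and take either of the two intervals. By \eqref{lip}, $F\geq-R^2$ and the increments of $F$ are at most $4s^7$. The range of $F$ therefore contains $2t^{0.96}$ disjoint intervals of length $4s^7$, each of which contains a value of $F$. So we can select $\sqrt t$ good indices $i$ at which the values of $F$ are $t^{1/3}$-separated.

The values of $f$ on $\Pi_i\cup(\Pi_i-e_1)$ determine $f$ on a cube of radius $r$, with amplification at most $C^r$. Together with \eqref{lip}, this gives a column with $x+e_1\in\Pi_i$ and
$$\log\max(|f(x)|,|f(x+e_1)|)=\psi_f(p_i(y))+O(s^{10}).$$
The same holds for $f^0=\alpha\cdot g^0_{w^*}$, since $f^0(x)=f(x)$ and $f^0(x+e_1)=f(x+e_1)+V_xf(x)$. By Lemma \ref{pascal}, this column has $|\alpha\cdot\gamma_x|\leq\exp(F(i)+2t^{1/4})$.

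When $V_x$ is resampled, with probability at least $\delta$ we have
$$|f^0(x+e_1)-V_xf^0(x)|\geq c\max(|f^0(x)|,|f^0(x+e_1)|).$$
Resampling $V_{x+e_1}$ next, we see that $\alpha\cdot\gamma_x$ misses any given disc of radius $\exp(F(i)-2t^{1/4})$ with probability at least $\delta^2$. In particular, the selected columns are distinct.

Condition on all other columns, and reveal the selected ones in decreasing order of $F(i)$. For the sum to lie within $2\rho$ of $\zeta$, each term must hit such a disc, whose centre is already determined. This has probability at most $(1-\delta^2)^{\sqrt t}\leq e^{-k^2}$. So $w^*$ is $2\rho$-sensitive at $y$.

We now count the flat sites. Suppose that the sites $y+q_l(e_2-e_3)$ are flat, with the same interval, for integers $0\leq q_0<\dots<q_k\leq t/20$ whose gaps are at least $t^{0.99}$. Let $i_0$ be the first integer of that interval, and put $\chi(q)=-\log\binom t{i_0+q}$. We have $p_i(y+q(e_2-e_3))=p_{i-q}(y)$. Hence the corresponding functions $f_l\in\mathcal W$ can be normalised so that
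$$|\psi_{f_l}(p_{i_0+q_m}(y))-\chi(q_l+q_m)|\leq t^{0.97},\qquad0\leq l,m\leq k .$$
Let $x^m$ maximise $|f_m|$ on $Q_r(p_{i_0+q_m}(y))$. The second differences of $\chi$ are at least $2/t$. So the matrix
$$f_l(x^m)\exp\big(-\tfrac12\chi(2q_l)-\tfrac12\chi(2q_m)\big)$$
has diagonal entries of modulus at least $\exp(-t^{0.97})$, and other entries of modulus at most $\exp(t^{0.97}-t^{0.98})$. It is invertible, which contradicts $\dim\mathcal W<k$. Consequently at most $Ckt^{-0.01}|Y|\leq|Y|/(4k)$ sites are flat.

Regularity of $y$ depends only on the potential in $Q_{t+1}(y)$. Apply Lemma \ref{pascal} and Hoeffding's inequality in each residue class modulo $10t$. Outside an event of probability $e^{-n}$, at most $|Y|/(4k)$ sites are not regular. This proves the claim.

\textbf{Step 3: one relation with fixed parameters.} Let $w$ be $\rho$-sensitive at $y$, and let $P$ be a fixed symmetric matrix of Hilbert--Schmidt norm $1$. Then, over the potential in the block,
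\begin{equation}\label{one}
\PP\big(|g_w(y)^\top Pg_w(y)|\leq e^{-R^3}\big)\leq(2e^{-k^2})^{1/4}.
\end{equation}
Indeed, let $X_1',X_2'$ be independent copies of $X_1,X_2$. By two applications of the Cauchy--Schwarz inequality, the fourth power of the left side is at most the probability that the event holds for all four combinations of copies. In that case, taking the alternating sum,
$$|(X_1-X_1')^\top P(X_2-X_2')|\leq2e^{-R^3}.$$
Some row of $P$ has norm at least $1/k$. So $|P(X_2-X_2')|\geq\rho/k$, except with probability $e^{-k^2}$. Given this, the left side is at least $\rho^2/k$, except with probability $e^{-k^2}$. This proves \eqref{one}.

\textbf{Step 4: all parameters at once.} Consider all triples $\xi=(w,B,\Theta)$ with $|w|\leq k$, with $B$ invertible, and with $\Theta$ symmetric and $\im\Theta>0$. They have $D\leq Ckn^{d-1}$ real coordinates. Choose a deterministic finite set $X$ of triples whose tuples $(w,(\widehat P_{\omega\omega'})_{\omega\neq\omega'})$ are $e^{-h}$-dense among all such tuples. Let $\xi^*\in X$ approximate the true triple. It is $\rho$-sensitive wherever $w^*$ is $2\rho$-sensitive. At each collision it satisfies \eqref{rel} with the bound $2e^{-h/4}$.

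Let $\phi(\xi)$ be the unit vector in the direction of
$$\Big(1,\ \big(w\otimes w\otimes\bar w\otimes\bar w\otimes\widehat P_{\omega\omega'}\otimes\overline{\widehat P_{\omega\omega'}}\big)_{\omega\neq\omega'}\Big).$$
The coordinates of this vector are rational functions of the real coordinates of $\xi$. After clearing denominators they become polynomials of degree at most $b=Ck4^k$. So the vectors $\phi(\xi)^{\otimes m}$ span a space of dimension at most
$$\binom{bm+D}D\leq(Cb)^{D+1}(5/4)^m.$$
Lemma \ref{cuts} applies with $\eta=e^{-3R^3}$ and $J\leq Ck^2n^{d-1}$.

For each $y$ and each \textit{label} $(\omega,\omega')$ there is a functional $\ell$ of norm at most $1$, depending only on the label and on the linear map $w\mapsto g_w(y)$, such that
$$e^{-Cn}|g_w(y)^\top\widehat P_{\omega\omega'}g_w(y)|^2\leq|\ell(\phi(\xi))|\leq|g_w(y)^\top\widehat P_{\omega\omega'}g_w(y)|^2 .$$
Since $h\geq n^A$, at each collision some label has $|\ell(\phi(\xi^*))|\leq\eta^J$.

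Fix a residue class of $Y$ modulo $10t$. It has $N\geq(n/10t)^d$ sites, and their blocks are disjoint. Reveal first the potential outside these blocks, and then the blocks in order of nondecreasing $y_1$. By \eqref{cone}, sensitivity at $y$ is decided before the block of $y$ is revealed. The map $w\mapsto g_w(y)$ is known immediately afterwards.

A \textit{record} consists of a set $I$ of at least $N/(2k)$ sites of the class, a subset $I_0\subset I$ of at most $J$ sites, and a label for each site of $I_0$. A record defines a decreasing process which starts from $X$. At each $y\in I$ we first keep only those $\xi$ which are $\rho$-sensitive at $y$, and call the resulting set $X_y$. If $y\in I_0$, we then keep only those with $|\ell(\phi(\xi))|\leq\eta^J$ for the recorded label.

For a fixed record, $X_y$ is known before the block of $y$ is revealed. Say that $y$ is \textit{lucky} if $X_y\neq\emptyset$ and $\pi_{X_y}\{|\ell\circ\phi|<\eta\}>1/2$ for some label. By \eqref{one} and Markov's inequality, this has conditional probability at most $2\cdot4^k(2e^{-k^2})^{1/4}\leq e^{-k^2/5}$. The probability that, for some record, all sites of $I\setminus I_0$ are lucky is therefore at most
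\begin{equation}\label{records}
2^N(4^kN+1)^J\exp\Big(-\frac{k^2}5\Big(\frac N{2k}-J\Big)\Big)\leq e^{-N}.
\end{equation}

Suppose that there are more than $|Y|/k$ collisions, and that the conclusion of Step 2 holds. Then some class contains a set $I$ of at least $N/(2k)$ collisions at which $\xi^*$ is $\rho$-sensitive. Run the process along $I$. Whenever $y$ is not lucky, put it into $I_0$ with the label of its collision. The point $\xi^*$ is never removed, and each site of $I_0$ produces a cut. By Lemma \ref{cuts}, $|I_0|\leq J$. So we have constructed a record counted in \eqref{records}.

The total failure probability is at most $R^{2d}e^{-\sqrt s}+e^{-n}+(10t)^d\exp(-(n/10t)^d)\leq e^{-k^2}$.
\end{proof}

\subsection{End of proof of Theorem \ref{local}}

We first show that a resonance at the origin is seen at many sites. Put $M'=M-ie^{-h}1_{\{0\}}$ and $G'=(M')^{-1}$. The matrix $M'$ satisfies our assumptions with $K+1$ in place of $K$. Call $y$ \textit{resonant} if $|G'(y,y)|\geq e^{h/2}$. Let $\mathcal B$ be the event that each $Y_j$ contains at least $k^{-1/3}|Y_j|$ resonant sites.

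Suppose that $|G(0,0)|\geq e^h$, and put $u=G\delta_0/G(0,0)$. Then $u(0)=1$ and $M'u=a\delta_0$ with $|a|\leq2e^{-h}$. By \eqref{ward},
\begin{equation}\label{spread}
|u(y)|^2\leq4e^{-2h}|G'(0,y)|^2\leq4e^{-h}\im G'(y,y).
\end{equation}
Apply Theorem \ref{holes} with $Z=\{0\}$ and with $s_0=\lfloor k^{1/(10d)}\rfloor$ in place of $s$. Outside an event of probability $R^{2d}e^{-\sqrt{s_0}}$, every cube of radius $s_0^3$ in $Y_j$ contains a site with $|u|\geq e^{-R^2}$. Such a site is resonant, so $\mathcal B$ occurs. Since $k\geq h^c$, it remains to prove that $\PP(\mathcal B)\leq\exp(-k^{1/4})$. Suppose that this fails.

Take independent copies $V^0,V^1$ of the potential and an independent uniform $\sigma\in\{0,1\}^{Q_h}$, and put $V_x=V_x^{\sigma_x}$. Call $x$ \textit{split} if $|V^0_x-V^1_x|\geq\delta$. Given $V$, the sites are split independently, each with probability at least $\delta$. Put $\theta=\frac12\delta k^{-1/3}$, and consider the following two properties.
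\begin{itemize}
\item[(a)] Each $Y_j$ contains at least $\theta|Y_j|$ split resonant sites.
\item[(b)] The conclusion of Lemma \ref{main} holds for $M'$, for every $j$ and every choice of $Z$ consisting of split sites, with the two values $V^0_x,V^1_x$ at $x\in Z$.
\end{itemize}
Property (a) has probability at least $\PP(\mathcal B)/2$. Property (b) fails with probability at most $k(3n)^{dk}e^{-k^2}\leq e^{-k}$. So we can fix $V^0,V^1$ such that the set $\mathcal F$ of all $\sigma$ satisfying (a) and (b) has density at least $q=\frac14\exp(-k^{1/4})$.

From now on $\sigma$ is uniform on $\mathcal F$, and $\mathsf H$ denotes entropy in bits. We choose split sites $y_j\in Y_j$ one after another, and put $Z_j=\{y_1,\dots,y_j\}$. By the chain rule,
\begin{equation}\label{chain}
\sum_{j=1}^k\mathsf H\big(\sigma_{y_j}\mid\sigma|_{Z_j^c}\big)=\mathsf H\big(\sigma|_{Z_k}\mid\sigma|_{Z_k^c}\big)\geq k-\log_2(1/q).
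\end{equation}
For $j\leq k/2+1$ the choice of $y_j$ is arbitrary.

Let $j>k/2+1$ and $Z=Z_{j-1}$, and let $y\in Y_j$ be split. Write $\sigma^y$ for $\sigma$ with its coordinate at $y$ changed. Suppose that $y$ is resonant for $\sigma$, and also for another element of $\mathcal F$ which agrees with $\sigma$ outside $Z$. Changing $\sigma_y$ adds the same number $v$, with $|v|\geq\delta$, to both values of $1/G'(y,y)$. The two new values of $G'(y,y)$ are within $Ce^{-h/2}$ of $1/v$. Hence $y$ is a collision for $\sigma^y$.

For each restriction to $Z^c$, there is at most one $\sigma\in\mathcal F$ for which $y$ is resonant and no second element exists. These $\sigma$ have total probability at most $2^{-|Z|}/q\leq\theta/4$. By (a) and (b),
$$\sum_{y\in Y_j\text{ split}}\big(\PP(y\text{ is a collision for }\sigma^y)-\PP(y\text{ is a collision for }\sigma)\big)\geq\Big(\theta-\frac\theta4-\frac1k\Big)|Y_j| .$$
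Choose $y_j$ for which the summand is at least $\theta/2$.

Being a collision does not depend on $\sigma|_Z$. So the summand is at most $\EE|2P-1|$, where $P=\PP(\sigma_{y_j}=1\mid\sigma|_{Z_j^c})$. The binary entropy of $P$ is at most $1-(2P-1)^2/2$. Hence the $j$-th term of \eqref{chain} is at most $1-\theta^2/8$. We conclude that
$$(k/2-1)\,\theta^2/8\leq\log_2(1/q).$$
The left side is at least $ck^{1/3}$ and the right side is at most $Ck^{1/4}$. This contradiction proves Theorem \ref{local}.\qed

\section{The Green function on the whole lattice}\label{s4}

Theorem \ref{local} requires a little absorption. On the whole lattice this requirement can be removed.

\begin{thm}\label{green}
Let $d\geq3$ and let $V$ satisfy \eqref{V}. There are $c,T_0>0$, depending only on $d,K,\delta$, such that
$$\PP\big(|G(0,0;z)|\geq T\big)\leq\exp\big(-(\log T)^c\big)\qquad\text{for all }T\geq T_0\text{ and all }z\in\CC\setminus\R .$$
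\end{thm}

\begin{proof}
We may assume that $\eps=\im z>0$ and that $|z|\leq4d+K+1$. Put $K'=6d+K+2$. Consider all operators
$$(Mf)(x)=\sum_{|y-x|=1}f(y)+(V_x+W_x)f(x)$$
on $\ell^2(\Z^d)$ with deterministic $W$ such that $|W_x|\leq K'-1/h$ and $\im W_x\leq-\eps$. They include $\Delta+V-z$. Let $q(h)$ be the supremum of $\PP(|G(x,x)|\geq e^h)$ over these operators and all sites $x$. We claim that for large $h$
\begin{equation}\label{rec}
q(h)\leq\exp(-(h-3)^c)+(3h)^dq(h^2).
\end{equation}

Take $x=0$ and suppose that $|G(0,0)|\geq e^h$. Put $u=G\delta_0/G(0,0)$, $\Lambda=Q_{h+1}$ and $M'=M-ie^{-h}1_{\{0\}}$. If $|u(y)|\geq e^{h^2}$ for some $y\in\Lambda$, then $|G'(y,y)|\geq e^{h^2}$ by \eqref{spread}. This accounts for the second term of \eqref{rec}.

Otherwise put $M''=M'-ie^{-h^3}1_\Lambda$. By \eqref{ward} and the Cauchy--Schwarz inequality,
$$1=(G''M''u)(0)\leq\big(\im G''(0,0)\big)^{1/2}\big(2e^{-h/2}+e^{-h^3/2}\|u1_\Lambda\|\big).$$
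So $|G''(0,0)|\geq e^{h-3}$. Condition on $V$ outside $Q_{h-3}$. The inverse of $G''|_{\Lambda\times\Lambda}$ is the Schur complement of $M''$. It differs from $M''|_{\Lambda\times\Lambda}$ by a symmetric matrix which is supported on the outer layer of $\Lambda$, depends only on $V$ outside $\Lambda$, and has nonpositive imaginary part. Theorem \ref{local} applies to it, with $h-3$ in place of $h$, and gives the first term of \eqref{rec}.

We have $q(h)=0$ as soon as $e^h>1/\eps$. Iterating \eqref{rec} along $h_j=h^{2^j}$ therefore gives
$$q(h)\leq\sum_{j\geq0}h_j^{2d}\exp(-(h_j-3)^c)\leq\exp(-h^{c/2}).$$
This bound does not depend on $\eps$.
\end{proof}

For an i.i.d.\ potential the integrated density of states is $\mathcal N(E)=\EE\langle\delta_0,1_{(-\infty,E]}(\Delta+V)\delta_0\rangle$.

\begin{thm}\label{ids}
Let $d\geq3$ and let $V$ be i.i.d., bounded and nonconstant. There is $c>0$ such that for all sufficiently small $\eps>0$ and all $E\in\R$
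$$\mathcal N(E+\eps)-\mathcal N(E-\eps)\leq\exp(-|\log\eps|^c).$$
\end{thm}

\begin{proof}
By the spectral theorem, the left side is at most $2\eps\,\EE\im G(0,0;E+i\eps)$. Since $|G|\leq1/\eps$, this is at most
$$2\sqrt\eps+2\,\PP\big(|G(0,0;E+i\eps)|\geq\eps^{-1/2}\big).$$
Apply Theorem \ref{green} and decrease $c$.
\end{proof}

\end{document}
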